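\documentclass[11pt, oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\met}{\mathrm g}
\newcommand{\mm}{\mathfrak m}
\newcommand{\curv}{\mathrm{curv}}
\newcommand{\Sec}{\operatorname{sec}}
\newcommand{\ric}{\operatorname{Ric}}
\newcommand{\hess}{\operatorname{Hess}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\GL}{\operatorname{GL}}
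\newcommand{\dgh}{d_{\mathrm{GH}}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tX}{\widetilde X}

\begin{document}
\title[]{Alexandrov spaces with displacement convex entropy and no
finite-dimensional approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The results of Petrunin and Serres on displacement convexity concern
Alexandrov spaces of finite dimension, and the natural way to go beyond them
is by approximation. We show that finite-dimensional spaces are not dense among
Alexandrov spaces. There is a compact space of curvature at least $-1$ whose
Gromov--Hausdorff distance to every Alexandrov space of curvature at least
$-k^2$, $k\ge1$, and of any finite dimension is at least $c/k$. This space is locally a
limit of Riemannian manifolds of bounded curvature, and it carries a measure
of full support whose entropy is displacement $K$-convex for some $K\in\R$.
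The obstruction is a holonomy. A dimension-free gradient flow argument shows
that any good approximation yields an integral linear representation of a
prescribed finitely presented group. For a natural family of
infinite-dimensional torus bundles over a closed manifold $M$ this is the
only obstruction: the bundle has finite-dimensional approximations if and
only if $\pi_1(M)$ is residually finite.
\end{abstract}

\maketitle

\section*{Introduction}

Petrunin \cite{PetLVS} proved that the entropy is displacement convex, in the
sense of Lott--Villani and Sturm \cite{LV,Sturm}, on a finite-dimensional
Alexandrov space of nonnegative curvature. Serres \cite{Serres}, building on
the smooth theory of Aishwarya, Rotem and Shenfeld \cite{ARS}, turned this
into a characterisation of nonnegative curvature by passing to a
block-diagonal entropy tensor. Finite dimension enters both results twice,
through the Hausdorff measure and through the parallel transport of
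\cite{PetPar}. The same hypothesis runs through most of the subject, from
\cite{BGP} to the recent solution of the boundary conjecture \cite{Lebedeva}.

The curvature condition itself does not mention dimension, and optimal
transport supplies natural infinite-dimensional examples. The familiar compact ones
are all limits of finite-dimensional spaces. A compact convex subset of
Hilbert space is the limit of its finite-dimensional projections, a compact
$\ell^2$-product is the limit of its partial products, and the Wasserstein
space of a closed nonnegatively curved manifold is the limit of the spaces of
empirical measures. Approximation is also how convex hypersurfaces of
Hilbert space are treated in \cite{Dahl}. This leads to a basic question.
\begin{quote}
\emph{Is every compact Alexandrov space a Gromov--Hausdorff limit of
finite-dimensional Alexandrov spaces with a common lower curvature bound?}
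\end{quote}
The dimensions of the approximating spaces may grow arbitrarily fast. A
positive answer would extend every dimension-free statement that is stable
under convergence from finite-dimensional spaces to all compact ones. We prove that the answer is negative.

\medskip
\noindent\textbf{Theorem 1} (Theorem~\ref{thm:main}, informally).
\emph{There is a compact Alexandrov space $X$ with $\curv\ge-1$ that is not a
limit of finite-dimensional Alexandrov spaces with any common lower curvature
bound. It is locally a limit of manifolds with $|\Sec|\le1$, and it carries a
measure of full support with displacement $K$-convex entropy, for some
$K\in\R$.}

\medskip
The space is a bundle of infinite-dimensional tori over a closed manifold
$M$. The group $\Gamma=\pi_1(M)$ permutes the circles of the fibre, and the
length of each circle varies along the base
(Definition~\ref{def:bundle}). For such bundles we determine when an
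approximation exists.

\medskip
\noindent\textbf{Theorem 2} (Theorem~\ref{thm:criterion}, informally).
\emph{Let the circles be indexed by $\Gamma/H$, with $H$ finitely generated.
The bundle is a limit of finite-dimensional Alexandrov spaces with a common
lower curvature bound if and only if $H$ is an intersection of subgroups of
finite index. In that case it is a limit of closed manifolds of uniformly
bounded curvature. For $H=\{1\}$ the condition says that $\Gamma$ is
residually finite.}

\medskip
The mechanism is the following. A space $Y$ at distance $\varepsilon$ from
$X$ sees only the finitely many circles that are much longer than
$\varepsilon$, so it might seem free to discard the others. A lower curvature
bound forbids this. Gradient flows show that the cohomology of the part of
$Y$ lying over a small ball of $M$ does not change as the ball moves, even
for classes far too small to be seen from $X$. We obtain a parallel transport
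of cohomology classes with an exact cocycle property
(Proposition~\ref{prop:cocycle}). If $Y$ has finite dimension, its holonomy is
a representation $\Gamma\to\GL_N(\Z)$, and the visible circles show that a
prescribed element of $\Gamma$ acts nontrivially
(Theorem~\ref{thm:holonomy}). That element then survives in a finite quotient.
For Theorem~1 we take a group of Houghton \cite{Houghton,Brown}, in which the
element can be chosen to die in every finite quotient.

That fibres keep their homotopy type under a lower curvature bound is a
classical principle. It goes back to Yamaguchi's fibration theorem
\cite{Yamaguchi} and to Perelman \cite{PerCollapse}, and gradient flows were
used for it in \cite{KPT,PetSemi,XuYao}; see also \cite{JiangYao}. Those works
concern a fixed finite dimension. We need a version whose constants do not
depend on $\dim Y$, and we prove it directly. Kapovitch \cite{Kapovitch}
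found local obstructions to a different approximation problem, that of
approximating a finite-dimensional space by manifolds of not much larger
dimension. Infinite-dimensional tori are standard examples in the subject
\cite{Plaut}. To our knowledge, no compact Alexandrov space was previously
known to admit no finite-dimensional approximation.

Our examples need some negative curvature. Whether every compact space with
$\curv\ge0$ is a limit of finite-dimensional ones is not decided here; see
Remark~\ref{rem:open}.

\section{Preliminaries and definition of the torus bundles}\label{sec:prelim}

\subsection{Preliminaries on Alexandrov geometry}\label{ss:prelim}

In this paper an \emph{Alexandrov space with $\curv\ge\kappa$} is a proper
geodesic space satisfying the Toponogov comparison with the model plane of
curvature $\kappa$. No bound on the dimension is assumed unless we say so.
We write $|xy|$ for distances. The following facts are standard, and
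\cite{AKP} treats them without restriction on the dimension.

\medskip
\noindent\textbf{Comparison.}
The condition $\curv\ge\kappa$ is local, by the Globalization Theorem, and it
passes to pointed Gromov--Hausdorff limits. Geodesics do not branch
\cite[Ch.~8]{AKP}. If $\curv\ge-k^2$ and $S$ is a nonempty closed set, then
$\psi=\dist(\cdot,S)$ satisfies
\begin{equation}\label{eq:semiconcave}
(\psi\circ\gamma)''\ \le\ k\coth(ka)\ \le\ k+\frac1a
\end{equation}
distributionally along every unit-speed geodesic $\gamma$ on which
$\psi\ge a>0$. Indeed, this holds for the distance to each point of $S$ and
is preserved by infima.

\medskip
\noindent\textbf{Gradient flows.}
Let the space be compact and let $\psi$ be as above. On
$\Omega=\{\psi>0\}$ the function $\psi$ has a gradient, and
$|\nabla_y\psi|\ge d_y\psi(v)$ for every geodesic direction $v$ at $y$. Its
gradient flow is a continuous map $\Phi:\Omega\times[0,\infty)\to\Omega$ with
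$\Phi_0=\Id$. The function $t\mapsto\psi(\Phi_t(y))$ is Lipschitz, and
\begin{equation}\label{eq:flow}
\frac{d^+}{dt}\,\psi(\Phi_t(y))=|\nabla_{\Phi_t(y)}\psi|^2 .
\end{equation}
See \cite[\S\S1--2]{PetSemi} for finite dimension and \cite[Ch.~16]{AKP} in
general. The flow exists for all positive times because it preserves the
compact sets $\{\psi\ge a\}$.

\medskip
\noindent\textbf{Local topology.}
We call a space \emph{locally simply connected} if every neighbourhood $U$ of
any point contains a neighbourhood of that point whose loops are contractible
in $U$. Finite-dimensional Alexandrov spaces are locally contractible
\cite{PerMorse,MY}, so they have this property. This is the only consequence
of finite dimension that we use.

\medskip
\noindent\textbf{Entropy.}
For a reference measure $\mm$, set $\Ent_\mm(\mu)=\int f\log f\,d\mm$ if
$\mu=f\mm$, and $\Ent_\mm(\mu)=+\infty$ if $\mu$ is not absolutely continuous.
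We say that the entropy is \emph{displacement $K$-convex} if
\begin{equation}\label{eq:CD}
\Ent_\mm(\mu_t)\le(1-t)\Ent_\mm(\mu_0)+t\Ent_\mm(\mu_1)
-\frac K2\,t(1-t)\,\mathscr W_2(\mu_0,\mu_1)^2
\end{equation}
along every $\mathscr W_2$-geodesic $(\mu_t)_{t\in[0,1]}$. This is the strong
form of the condition $\mathrm{CD}(K,\infty)$.

\subsection{Definition of the torus bundles}\label{ss:bundles}

Let $(M,\met)$ be a closed connected Riemannian manifold of positive
dimension. Let $\tM$ be its universal cover, $o\in\tM$ a base point and
$\Gamma$ the deck group. We write $\bar x\in M$ for the image of $x\in\tM$.
Let $I$ be a finite or countable set with an action of $\Gamma$, and put
$\T=\R/\Z$.

\begin{definition}\label{def:weight}
A \emph{weight} is a family of smooth functions $m_i=e^{-u_i}$ on $\tM$,
indexed by $i\in I$, such that
\begin{enumerate}
\item[(W1)] $u_{gi}(gx)=u_i(x)$ for all $g\in\Gamma$, $i\in I$, $x\in\tM$;
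\item[(W2)] for each $j\ge1$, $|\nabla^ju_i|$ is bounded on $\tM$ uniformly
in $i$;
\item[(W3)] $\sum_i m_i(o)^2<\infty$.
\end{enumerate}
It has \emph{finite energy} if $\sup_x\sum_i|\nabla u_i(x)|^2<\infty$.
\end{definition}

By (W2) we have $m_i(x)\le e^{C|ox|}m_i(o)$ for a constant $C$. Hence, for finite sets
$F\subset I$, the tails
\[
\tau_F(x):=\Big(\sum_{i\notin F}m_i(x)^2\Big)^{1/2}
\]
tend to $0$ uniformly on bounded sets as $F$ exhausts $I$.

\begin{lem}[existence of weights]\label{lem:weights}
Let $a:I\to\R$ satisfy $\sum_ie^{-2a(i)}<\infty$, and suppose that
$i\mapsto a(gi)-a(i)$ is bounded for each $g\in\Gamma$. Then $I$ admits a
weight. If these functions belong to $\ell^2(I)$, then $I$ admits a weight of
finite energy. Every transitive $\Gamma$-set admits a weight.
\end{lem}

\begin{proof}
Choose a smooth compactly supported $\chi\ge0$ on $\tM$ with
$\sum_g\chi(g^{-1}x)=1$, and set
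\[
u_i(x):=\sum_{g\in\Gamma}\chi(g^{-1}x)\,a(g^{-1}i).
\]
Then (W1) holds. Let $D\ni o$ be a bounded open set with $\Gamma D=\tM$. There
is a finite set $E\subset\Gamma$ such that, on $D$,
\[
u_i(x)-a(i)=\sum_{g\in E}\chi(g^{-1}x)\,\big(a(g^{-1}i)-a(i)\big).
\]
So $u_i-a(i)$ and each of its derivatives are bounded on $D$ by a constant
times $\max_{g\in E}|a(g^{-1}i)-a(i)|$. Together with (W1), this gives (W2),
(W3) and the assertion on the energy.

If the action is transitive, fix $i_0\in I$ and a symmetric generating set of
$\Gamma$ with $s<\infty$ elements. Let $a(i)$ be $\lambda$ times the distance from
$i_0$ to $i$ in the Schreier graph, where $e^{2\lambda}>s$. This function
satisfies both hypotheses.
\end{proof}

For a finite set $F\subset I$ consider the complete Riemannian manifold
\[
N_F:=\Big(\tM\times\T^F,\ \ \met_F=\met+\sum_{i\in F}m_i^2\,d\theta_i^2\Big),
\]
with distance $d_F$ and with the measure $\mm_F=\vol_\met\otimes\,d\theta$.
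Note that $\mm_F$ is not the Riemannian volume. We regard $d_F$ also as a
pseudo-distance on $\tX:=\tM\times\T^I$.

\begin{definition}\label{def:bundle}
Equip $\tX$ with $d:=\sup_Fd_F$ and with the product $\widetilde\mm$ of
$\vol_\met$ and the Haar probability measure. Let $\Gamma$ act by
$g(x,\theta)=(gx,g\theta)$, where $(g\theta)_i=\theta_{g^{-1}i}$. The
\emph{torus bundle} of the weight is $X:=\tX/\Gamma$, with the quotient
distance, the induced measure $\mm$, and the projection $p:X\to M$.
\end{definition}

\subsection{Curvature and entropy of the bundles}\label{ss:curvature}

\begin{lem}[bounds independent of the number of circles]\label{lem:curv}
Suppose that the curvature operator of $M$ has norm at most $A_0$, and that
$|\nabla u_i|\le C$ and $\|\hess u_i\|\le C$ for $i\in F$. Then $N_F$ has
$|\Sec|\le A:=\max\{A_0,\,C+C^2\}$. The Bakry--\'Emery Ricci tensor of
$(N_F,\mm_F)$ is
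\begin{equation}\label{eq:BE}
\ric_\met-\sum_{i\in F}du_i\otimes du_i
+\sum_{i\in F}(\Delta u_i)\,m_i^2\,d\theta_i^2 .
\end{equation}
\end{lem}

\begin{proof}
Translations of $\T^F$ are isometries, so we may work at a point $(x,0)$. Put
$P=T_x\tM$ and $U_i=m_i^{-1}\partial_{\theta_i}$. The reflections
$\theta_i\mapsto-\theta_i$ are isometries fixing this point. The group they
generate acts on the summands of
\[
\Lambda^2T_{(x,0)}N_F=\Lambda^2P\ \oplus\ \bigoplus_i(P\wedge U_i)\ \oplus\
\bigoplus_{\{i,j\}}\R\,U_i\wedge U_j
\]
by pairwise distinct characters. Therefore the curvature operator preserves
each summand. By the warped product formulas, its blocks are respectively the
curvature operator of $\tM$, the forms
\[
-\frac{\hess m_i}{m_i}=\hess u_i-du_i\otimes du_i ,
\]
and the numbers $-\langle\nabla u_i,\nabla u_j\rangle$. Each block has norm at
most $A$, and hence so does the whole operator.

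Next, $\mm_F=e^{-V}\vol_{\met_F}$ with $V=-\sum_{i\in F}u_i$. By the same
symmetries, $\ric$ and $\hess V$ are block-diagonal for the splitting
$P\oplus\bigoplus_i\R U_i$. On $P$ we have
\[
\ric=\ric_\met+\sum_i(\hess u_i-du_i\otimes du_i),\qquad
\hess V=-\sum_i\hess u_i ,
\]
while
\[
\ric(U_i,U_i)=\Delta u_i-\sum_{j\in F}\langle\nabla u_i,\nabla u_j\rangle,
\qquad
\hess V(U_i,U_i)=\sum_{j\in F}\langle\nabla u_i,\nabla u_j\rangle .
\]
Adding gives \eqref{eq:BE}.
\end{proof}

\begin{prop}\label{prop:bundle}
The space $\tX$ is proper and geodesic, and it is the pointed
Gromov--Hausdorff limit of the manifolds $N_F$. The map $\tX\to X$ is a
locally isometric covering, and $X$ is a compact Alexandrov space with
$\curv\ge-A$. The projection $p$ is a submetry: it is $1$-Lipschitz, and for
all $z\in X$ and $b\in M$ there is $z'\in p^{-1}(b)$ with $|zz'|=|p(z)\,b|$.
\end{prop}

\begin{proof}
For $F\subset F'$ the projection $N_{F'}\to N_F$ is $1$-Lipschitz. Conversely,
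we can lift a geodesic of $N_F$ to $N_{F'}$ with the additional coordinates
held constant, and adjust these coordinates inside the fibre at one end. Hence
\begin{equation}\label{eq:tail}
d_F(z,z')\ \le\ d(z,z')\ \le\ d_F(z,z')+\tau_F(x)
\end{equation}
whenever $z$ or $z'$ lies over $x$. It follows that $d$ is a distance which
induces the product topology. Its closed balls are compact, since they lie
over bounded subsets of $\tM$. By \eqref{eq:tail}, the surjections
$\tX\to N_F$ have distortion tending to zero on bounded sets, which proves the
convergence. Midpoints in $N_F$ lift to approximate midpoints in $\tX$, so
$\tX$ is geodesic. By Lemma~\ref{lem:curv} it has $\curv\ge-A$.

By (W1), an element $g\in\Gamma$ maps $N_F$ isometrically onto $N_{gF}$. Thus
$\Gamma$ acts on $\tX$ by measure-preserving isometries. A nontrivial element
moves every point by at least $2\inj M$, because it does so in $\tM$.
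Therefore $\tX\to X$ is a locally isometric covering, and $X$ has
$\curv\ge-A$ by globalization. It is compact because $M$ and $\T^I$ are.
Finally, $d(z,z')\ge|xx'|$ for $z,z'$ over $x,x'$, with equality when the
$\theta$-coordinates agree. This shows that $p$ is a submetry.
\end{proof}

\begin{prop}\label{prop:entropy}
If the weight has finite energy, then the entropy of $(X,\mm)$ is displacement
$K$-convex for some $K\in\R$.
\end{prop}

This follows from \eqref{eq:BE} by a limiting argument, which is given in
Appendix~\ref{app:entropy}. It plays no role in the obstruction itself.

\section{Nearby Alexandrov spaces carry a linear holonomy}\label{sec:holonomy}

We now show that a single good approximation of a torus bundle produces a
linear representation of $\Gamma$ which remembers a prescribed finite part of
the action on $I$.

\begin{thm}\label{thm:holonomy}
Let $X$ be the torus bundle of a weight, let $i\in I$, and let
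$E\subset\Gamma$ be finite. There is $c>0$ with the following property. Let
$k\ge1$, and let $Y$ be a compact, locally simply connected Alexandrov space
with $\curv\ge-k^2$ and $\dgh(X,Y)<c/k$. Then there are an integer $N$, a
homomorphism $h:\Gamma\to\GL_N(\Z)$ and a vector $\xi\in\Z^N$ such that, for
every $g\in E$,
\[
h(g)\xi=\xi\quad\Longleftrightarrow\quad gi=i .
\]
\end{thm}

\subsection{A dimension-free transport of cohomology classes}\label{ss:transport}

In this subsection $p:X\to M$ may be any submetry from a compact metric
space, and $Y$ may be any compact Alexandrov space with $\curv\ge-k^2$.

\medskip
\noindent\emph{Conventions.} We fix positive numbers $r$, $R$, $\varepsilon$
with
\begin{equation}\label{eq:scales}
R=100\,r\le\min\Big\{\frac1k,\ \frac{\inj M}2\Big\},\qquad
\varepsilon\le\frac r{100},
\end{equation}
and we assume that $\dgh(X,Y)<\varepsilon$. Place $X$ and $Y$ in a common
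metric space at Hausdorff distance less than $\varepsilon$. Choose a map
$\varphi:Y\to X$ with $|y\,\varphi(y)|<\varepsilon$, and set
$\beta=p\circ\varphi:Y\to M$. These maps need not be continuous. Since $p$ is
a submetry, the following hold.
\begin{enumerate}
\item[(a)] $|\beta(y)\,\beta(y')|\le|yy'|+2\varepsilon$ for all $y,y'\in Y$.
\item[(b)] For all $y\in Y$ and $b\in M$ there is $y'\in Y$ with
\[
|yy'|\le|\beta(y)\,b|+2\varepsilon,\qquad|\beta(y')\,b|\le2\varepsilon .
\]
\end{enumerate}
For $b\in M$ let $S_b$ be the closure of $\{y:|\beta(y)\,b|\ge R\}$, and
define
\[
\psi_b:=\dist(\cdot,S_b),\qquad\rho_b:=R-\psi_b,\qquad
V_s(b):=\{y\in Y:\rho_b(y)<s\}.
\]
The function $\rho_b$ is $1$-Lipschitz. The next lemma shows that the open set
$V_s(b)$ is essentially the part of $Y$ lying over $B(b,s)$.

\begin{lem}\label{lem:rho}
The set $S_b$ is nonempty, and for all $y\in Y$,
\[
\big|\rho_b(y)-\min\{|\beta(y)\,b|,R\}\big|\le4\varepsilon .
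\]
In particular, $V_s(b')\subset V_{s+2r}(b)$ whenever $|bb'|\le r$.
\end{lem}

\begin{proof}
Put $t=|\beta(y)\,b|$. If $t\ge R$, then $y\in S_b$ and $\rho_b(y)=R$. Suppose
that $t<R$. As $R+2\varepsilon<\inj M$, a geodesic from $b$ through $\beta(y)$
reaches a point $b_1$ with $|bb_1|=R+2\varepsilon$ and
$|\beta(y)\,b_1|=R+2\varepsilon-t$. Property (b), applied to $y$ and $b_1$,
gives a point of $S_b$ within distance $R-t+4\varepsilon$ of $y$. Property (a)
gives $\psi_b(y)\ge R-t-2\varepsilon$. This proves the estimate. If
$|bb'|\le r$, it follows that $|\rho_b-\rho_{b'}|\le r+8\varepsilon<2r$.
\end{proof}

The curvature bound on $Y$ is used only in the following lemma.

\begin{lem}[no critical points]\label{lem:deform}
For $r\le s\le s'\le50r$, the inclusion $V_s(b)\subset V_{s'}(b)$ is a homotopy
equivalence.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:gradbound}
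|\nabla_y\psi_b|\ge\tfrac12\qquad\text{if}\quad r/2\le\rho_b(y)\le50r .
\end{equation}
Put $t=|\beta(y)\,b|$. By Lemma~\ref{lem:rho} we have $r/4<t<R$ and
$\rho_b(y)\ge t-4\varepsilon$. Apply (b) to $y$ and to the point of the
geodesic from $\beta(y)$ to $b$ at distance $r/4$ from $\beta(y)$. We obtain
$y'\in Y$ with
\[
\ell:=|yy'|\le\frac r4+2\varepsilon\le0.27\,r,\qquad
|\beta(y')\,b|\le t-\frac r4+2\varepsilon .
\]
Lemma~\ref{lem:rho} gives $\rho_b(y')\le t-r/4+6\varepsilon$, so
\[
\psi_b(y')-\psi_b(y)\ \ge\ \frac r4-10\,\varepsilon\ \ge\ 0.15\,r .
\]
On a minimizing geodesic from $y$ to $y'$ we have $\psi_b\ge49r$. Since
$k\le1/(100r)$, inequality \eqref{eq:semiconcave} bounds the second derivative
of $\psi_b$ along this geodesic by $1/(30r)$. If $v$ is its initial direction,
then
\[
d_y\psi_b(v)\ \ge\ \frac{\psi_b(y')-\psi_b(y)}\ell-\frac\ell{60\,r}
\ \ge\ \frac{0.15}{0.27}-\frac{0.27}{60}\ >\ \frac12 .
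\]
This proves \eqref{eq:gradbound}.

Let $\Phi$ be the gradient flow of $\psi_b$. By \eqref{eq:flow}, the function
$\rho_b$ does not increase along the flow, so $V_s(b)$ and $V_{s'}(b)$ are
invariant. By \eqref{eq:gradbound}, it decreases at rate at least $1/4$ as
long as it lies in $[r/2,50r]$. Hence $\Phi_{200r}$ maps $V_{50r}(b)$ into
$V_r(b)$. The map $\Phi_{200r}:V_{s'}(b)\to V_s(b)$ is therefore a homotopy
inverse of the inclusion, both homotopies being given by the flow.
\end{proof}

Using singular cohomology, set
\[
L(b):=H^1(V_r(b);\Z)=\operatorname{Hom}\big(H_1(V_r(b);\Z),\Z\big).
\]

\begin{lem}[finite rank]\label{lem:rank}
If $Y$ is locally simply connected, then $L(b)$ is a free abelian group of
finite rank.
\end{lem}

\begin{proof}
By compactness there is $\delta\in(0,r/10)$ such that every loop in $Y$ of
diameter at most $6\delta$ is contractible within distance $r/2$ of any of its
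points. Choose a finite $\delta$-dense subset $Q$ of $V_r(b)$. Join every two
points of $Q$ at distance at most $3\delta$ by a minimizing geodesic. This
defines a continuous map from a finite graph $G$ to $V_{2r}(b)$.

Cut a given loop in $V_r(b)$ into arcs of diameter at most $\delta$, and join
each division point to a nearest point of $Q$ by a minimizing geodesic. Each
arc, the two segments at its ends and the corresponding edge of $G$ (possibly
constant) form a loop of diameter at most $6\delta$. This loop is contractible
in $V_{2r}(b)$. So the image of $H_1(V_r(b))\to H_1(V_{2r}(b))$ is contained in
the image of the finitely generated group $H_1(G)$. By
Lemma~\ref{lem:deform} the former map is an isomorphism. Hence $H_1(V_r(b))$ is
finitely generated.
\end{proof}

By Lemma~\ref{lem:deform}, a class in $L(b)$ extends uniquely to $V_s(b)$ for
every $s\in[r,50r]$. When $|bb'|\le r$, we define
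\[
T_{b'b}:L(b)\to L(b')
\]
by extending a class to $V_{3r}(b)$ and restricting it to
$V_r(b')\subset V_{3r}(b)$.

\begin{prop}[exact cocycle]\label{prop:cocycle}
There are isomorphisms $\widetilde T_{x'x}:L(\bar x)\to L(\bar x')$, defined for
all $x,x'\in\tM$, which agree with $T_{\bar x'\bar x}$ when $|xx'|\le r$ and
satisfy
\begin{equation}\label{eq:cocycle}
\widetilde T_{x''x'}\circ\widetilde T_{x'x}=\widetilde T_{x''x},\qquad
\widetilde T_{gx',gx}=\widetilde T_{x'x}\quad(g\in\Gamma).
\end{equation}
Consequently $h(g):=\widetilde T_{o,go}$ defines a representation of $\Gamma$
on $L(\bar o)$.
\end{prop}

\begin{proof}
Let $b,b',b''\in M$ have pairwise distances at most $r$. Extend
$\xi\in L(b)$ to a class $\hat\xi$ on $V_{5r}(b)$. Since
$V_{3r}(b')\subset V_{5r}(b)$, the restriction of $\hat\xi$ to $V_{3r}(b')$ is
the unique extension of $T_{b'b}\xi$. Restricting further to $V_r(b'')$ gives
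\begin{equation}\label{eq:localcocycle}
T_{b''b'}\circ T_{b'b}=T_{b''b}.
\end{equation}
As $T_{bb}=\Id$, each $T_{b'b}$ is invertible, with inverse $T_{bb'}$.

Given a path in $M$, cut it into arcs of diameter at most $r$ and compose the
maps $T$ between consecutive division points. By \eqref{eq:localcocycle} the
result is unchanged by refinement, so it depends only on the path. It is also
unchanged by a homotopy with fixed endpoints: cut the homotopy into squares
whose images have diameter at most $r$, and apply \eqref{eq:localcocycle} in
each square. Let $\widetilde T_{x'x}$ be the transport along the projection of
any path from $x$ to $x'$. It is well defined because $\tM$ is simply
connected, and it satisfies \eqref{eq:cocycle}. Finally,
\[
h(g)h(g')=\widetilde T_{o,go}\circ\widetilde T_{go,gg'o}=h(gg').\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:holonomy}}\label{ss:proofholonomy}

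It remains to find classes in $L(\bar o)$ on which the holonomy can be
computed. They come from the long circles of $X$.

\medskip
\noindent\textbf{Step 0 (constants).}
Choose $D$ with $|o\,go|\le D$ for all $g\in E$, and let $\mu>0$ be the minimum
of $m_i$ on the closed ball of radius $D+1$ about $o$. Put
\[
r_1:=\frac1{100}\min\Big\{1,\frac{\inj M}2\Big\},\qquad
c:=\frac1{100}\min\{r_1,\mu\}.
\]
Given $k\ge1$ and $Y$ as in the statement, set $r=r_1/k$, $R=100r$ and
$\varepsilon=c/k$. Then \eqref{eq:scales} holds, and moreover $R\le1$ and
$\varepsilon\le\mu/100$. By Lemma~\ref{lem:rank} and
Proposition~\ref{prop:cocycle}, we obtain a representation $h$ of $\Gamma$ on
$L(\bar o)\cong\Z^N$.

\medskip
\noindent\textbf{Step 1 (visible circles define classes).}
For $x\in\tM$, the covering $\tX\to X$ identifies $B(x,R)\times\T^I$ with
$p^{-1}(B(\bar x,R))$. Let $\theta^x_j$, $j\in I$, be the resulting $\T$-valued
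coordinates on the latter set. By the definition of the action,
\begin{equation}\label{eq:equivariance}
\theta^{gx}_j=\theta^x_{g^{-1}j}.
\end{equation}
Call $j$ \emph{visible at $x$} if $m_j\ge\mu$ on $B(x,R)$. In that case
\begin{equation}\label{eq:lip}
\big|\theta^x_j(z)\,\theta^x_j(z')\big|_{\T}\le\frac{|zz'|}\mu
\qquad\text{for }z,z'\in p^{-1}(B(\bar x,10r))\text{ with }|zz'|\le r .
\end{equation}
Indeed, a minimizing geodesic from $z$ to $z'$ lifts to the chart. So the
images of the two points in $N_{\{j\}}$ are joined by a geodesic of length at
most $|zz'|$. That geodesic lies over $B(x,11r)$, where $m_j\ge\mu$.

Write $\mathrm e(t)=\exp(2\pi\sqrt{-1}\,t)$, and let $j$ be visible at $x$.
By Lemma~\ref{lem:rho}, $\beta$ maps $V_{3r}(\bar x)$ into $B(\bar x,4r)$, so we
can define
\[
f^x_j:=\mathrm e\circ\theta^x_j\circ\varphi\ :\ V_{3r}(\bar x)\to\C .
\]
This function has modulus one. By \eqref{eq:lip}, its values at two points at
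distance less than $\varepsilon$ differ by at most $6\pi\varepsilon/\mu<1/5$.
Take a partition of unity $(\chi_a)$ on $V_{3r}(\bar x)$ subordinate to balls
$B(y_a,\varepsilon)$ with $y_a\in V_{3r}(\bar x)$. Then
$\hat f^x_j:=\sum_a\chi_a\,f^x_j(y_a)$ is continuous and
\begin{equation}\label{eq:approx}
|\hat f^x_j-f^x_j|<\tfrac15 .
\end{equation}
Pull back the standard generator of $H^1(\C\setminus\{0\};\Z)$ by
$\hat f^x_j$, and let $\xi^x_j\in L(\bar x)$ be the restriction of this class to
$V_r(\bar x)$.

Two continuous functions that are everywhere at distance less than $1$ from the
same function of modulus one are linearly homotopic in $\C\setminus\{0\}$.
Hence $\xi^x_j$ depends only on the restriction of $f^x_j$ to $V_r(\bar x)$.

\medskip
\noindent\textbf{Step 2 (these classes are parallel).}
Suppose that $|xx'|\le r$ and that $j$ is visible at both points. The
coordinates $\theta^x_j$ and $\theta^{x'}_j$ agree over $B(\bar x',2r)$. So
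$f^x_j=f^{x'}_j$ on $V_r(\bar x')$, and Step~1 gives
$T_{\bar x'\bar x}\,\xi^x_j=\xi^{x'}_j$.

Let $g\in E$. By the choice of $\mu$, the index $i$ is visible at every point
of a minimizing geodesic from $o$ to $go$. By (W1), $g^{-1}i$ is then visible
at $o$. Subdividing the geodesic and using \eqref{eq:equivariance}, we find
\begin{equation}\label{eq:holonomy}
h(g)^{-1}\xi^o_i=\widetilde T_{go,o}\,\xi^o_i=\xi^{go}_i=\xi^o_{g^{-1}i}.
\end{equation}

\medskip
\noindent\textbf{Step 3 (distinct circles give distinct classes).}
Let $j\ne i$ be visible at $o$. We show that $\xi^o_j\ne\xi^o_i$. Consider the
loop $z(t)$, $t\in[0,1]$, in $p^{-1}(\bar o)$ on which $\theta^o_i=t$ and all
other coordinates vanish. Choose $n\ge100$ so large that consecutive points
$z_l=z(l/n)$ are at distance at most $\varepsilon$. Pick $y_l\in Y$ with
$|y_lz_l|<\varepsilon$ and $y_n=y_0$. Let $\sigma$ be the loop in $Y$ which
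follows a minimizing geodesic from $y_l$ to $y_{l+1}$ on each interval
$[l/n,(l+1)/n]$.

These geodesics have length at most $3\varepsilon$, so
$|\varphi(\sigma(t))\,z_l|\le5\varepsilon$ on the $l$-th interval. By
Lemma~\ref{lem:rho} we have $\rho_{\bar o}(\sigma(t))\le9\varepsilon<r$, and
therefore $\sigma$ lies in $V_r(\bar o)$. By \eqref{eq:lip} and
\eqref{eq:approx}, for all $t$,
\[
\big|\hat f^o_i(\sigma(t))-\mathrm e(t)\big|
\le\frac15+\frac{10\pi\varepsilon}\mu+\frac{2\pi}n<1,
\qquad
\big|\hat f^o_j(\sigma(t))-1\big|\le\frac15+\frac{10\pi\varepsilon}\mu<1 .
\]
Thus $\xi^o_i$ takes the value $1$ on $\sigma$, while $\xi^o_j$ takes the value
$0$.

\medskip
\noindent\textbf{Step 4 (conclusion).}
Set $\xi=\xi^o_i$. By \eqref{eq:holonomy} and Step~3, an element $g\in E$ fixes
$\xi$ exactly when $g^{-1}i=i$. \qed

\begin{rem}
The integer $N$ depends on $Y$, and we make no attempt to bound it. The
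relations of $\Gamma$ hold on all of $L(\bar o)$, including the classes that
correspond to nothing visible in $X$. This is why the argument survives when
$\dim Y$ tends to infinity.
\end{rem}

\section{Finite-dimensional approximation is equivalent to separability}
\label{sec:criterion}

A subgroup $H\subset\Gamma$ is \emph{separable} if it is an intersection of
subgroups of finite index. The group $\Gamma$ is \emph{residually finite} if
its trivial subgroup is separable. By Lemma~\ref{lem:weights}, weights on
$\Gamma/H$ exist for every $H$.

\begin{thm}\label{thm:criterion}
Let $H\subset\Gamma$ be a finitely generated subgroup, and let $X$ be the torus
bundle of any weight on $I=\Gamma/H$. The following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is separable in $\Gamma$.
\item[(ii)] $X$ is a Gromov--Hausdorff limit of closed Riemannian manifolds
with a common bound on $|\Sec|$.
\item[(iii)] $X$ is a Gromov--Hausdorff limit of compact finite-dimensional
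Alexandrov spaces with a common lower curvature bound.
\item[(iv)] $X$ is a Gromov--Hausdorff limit of compact, locally simply
connected Alexandrov spaces with a common lower curvature bound.
\end{enumerate}
\end{thm}

The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) are clear. We prove
the other two and then construct the counterexample.

\subsection{Approximation implies separability}\label{ss:necessary}

Assume (iv). Let $i=H\in I$ and let $g\notin H$. Let $E$ consist of $g$ and of
a finite generating set of $H$. Theorem~\ref{thm:holonomy}, applied to a
sufficiently close approximation, gives $h:\Gamma\to\GL_N(\Z)$ and a vector
$\xi\in\Z^N$ which is fixed by $H$ but not by $g$. Choose a prime $q$ with
$h(g)\xi\not\equiv\xi\pmod q$. The stabiliser of the image of $\xi$ in the
finite set $(\Z/q\Z)^N$ has finite index in $\Gamma$, contains $H$, and does not
contain $g$. This proves (i).

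\subsection{Separability implies approximation by manifolds}\label{ss:sufficient}

Assume (i). Since $\Gamma$ is countable, there are subgroups
$H_1\supset H_2\supset\cdots$ of finite index with intersection $H$. Let
$q_n:I\to I_n:=\Gamma/H_n$ be the natural map. Any two distinct elements of $I$
have distinct images for all large $n$.

\medskip
\noindent\textbf{Step 1 (the manifolds).}
For $J\in I_n$ define
\[
m_J^2=e^{-2u_J}:=\sum_{i\in q_n^{-1}(J)}m_i^2 .
\]
By (W2) and (W3) the series converges locally uniformly with all its
derivatives. The family $(m_J)$ satisfies (W1). Put $w_i=m_i^2/m_J^2$ for
$i\in q_n^{-1}(J)$, so that $\sum w_i=1$. Then
\[
du_J=\sum w_i\,du_i,\qquad
\hess u_J=\sum w_i\hess u_i-2\Big(\sum w_i\,du_i\otimes du_i-du_J\otimes du_J\Big).
\]
Hence $|\nabla u_J|$ and $\|\hess u_J\|$ are bounded independently of $n$ and
$J$. Let $\tX_n=\tM\times\T^{I_n}$ carry the metric
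$\met+\sum_Jm_J^2\,d\theta_J^2$, with distance $d_n$. The quotients
$X_n=\tX_n/\Gamma$ are closed Riemannian manifolds, and by
Lemma~\ref{lem:curv} they have a common bound on $|\Sec|$.

\medskip
\noindent\textbf{Step 2 (convergence).}
Define $\iota_n:\tX_n\to\tX$ by $\iota_n(x,\theta)=(x,\theta\circ q_n)$. This map
is $\Gamma$-equivariant. It is $1$-Lipschitz, because the pull-back of each
$\met_F$ is bounded by the metric of $\tX_n$. So it induces a $1$-Lipschitz map
$X_n\to X$.

Let $D=\diam X$, let $B\subset\tM$ be the closed ball of radius $2D$ about $o$,
and fix $\eta>0$. Choose a finite $F\subset I$ with $\tau_F\le\eta$ on $B$. For
large $n$, the map $q_n$ is injective on $F$ and
\[
m_{q_n(i)}\le(1+\eta)\,m_i\qquad\text{on }B,\text{ for all }i\in F,
\]
because the other elements of the fibre of $q_n$ through $i$ eventually leave
every finite set. By injectivity, every point of $\tX$ over $B$ has the same
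image in $N_F$ as some point of $\iota_n(\tX_n)$. By \eqref{eq:tail}, the image
of $X_n$ is therefore $\eta$-dense in $X$.

Two given points of $X_n$ have lifts $z,z'$ such that $z$ lies over a point
within distance $D$ of $o$, and such that $\ell:=d(\iota_nz,\iota_nz')$ is the
distance between their images in $X$. In particular $\ell\le D$. A minimizing
geodesic of $N_F$ between the projections of $\iota_nz$ and $\iota_nz'$ has
length at most $\ell$ and lies over $B$. Read its $F$-coordinates as
$q_n(F)$-coordinates, and hold the other coordinates constant. This gives a path
in $\tX_n$ starting at $z$, of length at most $(1+\eta)\ell$. Adjusting the
remaining coordinates in the last fibre costs at most $\eta$. Hence
\[
d_n(z,z')\le\ell+\eta\,(D+1).
\]
The maps $X_n\to X$ thus have distortion at most $\eta(D+1)$ and $\eta$-dense
image for large $n$. As $\eta$ is arbitrary, $X_n\to X$. This proves (ii) and
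completes the proof of Theorem~\ref{thm:criterion}. \qed

\subsection{A space with no finite-dimensional approximation}\label{ss:example}

Every finitely presented group is the fundamental group of a closed
$4$-manifold. So Theorem~\ref{thm:criterion} turns every finitely presented
group that is not residually finite into a counterexample. To obtain a convex
entropy as well, we use an action whose Schreier graph has linear growth.

\begin{thm}\label{thm:main}
There are a compact Alexandrov space $X$ with $\curv\ge-1$ and a constant $c>0$
with the following properties.
\begin{enumerate}
\item[(i)] For every $k\ge1$ and every compact finite-dimensional Alexandrov
space $Y$ with $\curv\ge-k^2$,
\[
\dgh(X,Y)\ \ge\ \frac ck .
\]
The same holds for infinite-dimensional $Y$ that are locally simply connected.
\item[(ii)] $X$ has a locally isometric covering which is a pointed
Gromov--Hausdorff limit of complete Riemannian manifolds with $|\Sec|\le1$.
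\item[(iii)] $X$ carries a probability measure of full support whose entropy is
displacement $K$-convex for some $K\in\R$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $I=\{1,2,3\}\times\{1,2,\dots\}$. Let $\Gamma$ be Houghton's group
\cite{Houghton}, which consists of the permutations $g$ of $I$ for which there
are integers $t_1,t_2,t_3$ with $g(\alpha,n)=(\alpha,n+t_\alpha)$ for all large
$n$. This group is finitely presented, by a theorem of Brown
\cite[\S5]{Brown}. Choose a closed Riemannian $4$-manifold $M$ with
$\pi_1(M)=\Gamma$.

The function $a(\alpha,n)=\log n$ satisfies $\sum_ie^{-2a(i)}<\infty$. For each
$g\in\Gamma$ we have $a(g(\alpha,n))-a(\alpha,n)=O(1/n)$. By
Lemma~\ref{lem:weights} there is a weight of finite energy on $I$. Let $X$ be
its torus bundle.

The group $\Gamma$ contains the group of even permutations of $I$ with finite
support. That group is infinite and simple, so every homomorphism from $\Gamma$
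to a finite group is trivial on it. Fix $i\in I$ and a $3$-cycle $g$ that moves
$i$. For any homomorphism $h:\Gamma\to\GL_N(\Z)$, the matrix $h(g)$ is congruent
to the identity modulo every prime, and so $h(g)=\Id$. The conclusion of
Theorem~\ref{thm:holonomy} for $E=\{g\}$ is therefore impossible. Hence
$\dgh(X,Y)\ge c/k$ for all $Y$ as in (i).

Finally, multiply the distance of $X$ by $\lambda=\max\{1,\sqrt A\}$ and
normalise $\mm$. Then $\curv\ge-1$, and (ii) and (iii) follow from
Propositions~\ref{prop:bundle} and~\ref{prop:entropy}. Property (i) persists
with the same $c$, as one sees by applying the previous estimate to
$\lambda^{-1}Y$, which has $\curv\ge-(\lambda k)^2$.
\end{proof}

\begin{rem}
Unlike the curvature bound itself, the existence of finite-dimensional
approximations is not a local property, by (i) and (ii). Infinite
dimensionality can also be stable: every compact space with $\curv\ge-1$ at
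distance less than $c$ from $X$ has infinite dimension, and is not even locally
simply connected.
\end{rem}

\begin{rem}[what is not proved]\label{rem:open}
The truncations $N_F$ cannot be made nonnegatively curved. If they were, each
$m_i$ would be a positive concave function on the complete manifold $\tM$,
hence constant, and (W1) and (W3) would force every orbit in $I$ to be finite.
We therefore leave open whether every compact Alexandrov space with
$\curv\ge0$ is a limit of finite-dimensional ones. We also make no claim about
approximation by spaces that satisfy only a lower Ricci bound, since
Lemma~\ref{lem:deform} uses the sectional bound \eqref{eq:semiconcave}.
\end{rem}

\appendix

\section{Displacement convexity on the torus bundles}\label{app:entropy}

We prove Proposition~\ref{prop:entropy}, first on the covering and then on
the quotient. The weight is assumed to have finite energy.

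\begin{lem}[convexity on the covering]\label{lem:cover}
The entropy of $(\tX,\widetilde\mm)$ is displacement $K$-convex for some
$K\in\R$.
\end{lem}

\begin{proof}
By (W2) and the energy bound, the tensor \eqref{eq:BE} is at least $K\met_F$,
with $K$ independent of $F$. So each $(N_F,d_F,\mm_F)$ is an
$\mathrm{RCD}(K,\infty)$ space. The projections $\tX\to N_F$ push
$\widetilde\mm$ forward to $\mm_F$, and by \eqref{eq:tail} their distortion
tends to zero on bounded sets. Thus $(\tX,d,\widetilde\mm)$ is the pointed
measured Gromov--Hausdorff limit of these spaces. The condition
$\mathrm{RCD}(K,\infty)$ is stable under such limits \cite{GMS}, and it implies
\eqref{eq:CD} along every geodesic \cite{AGS,AGMR}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Write $\varpi:\tX\to X$ for the covering. Let $(\mu_t)$ be a
$\mathscr W_2$-geodesic on $X$ whose endpoints have finite entropy. It is
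induced by an optimal dynamical plan $\Pi$ on the minimizing geodesics of $X$
\cite[Ch.~7]{Villani}. Fix a bounded Borel fundamental domain for $\Gamma$ in
$\tX$, and lift each geodesic so that it starts in this domain. Let
$\widetilde\mu_t$ be the time-$t$ marginal of the lifted plan. Lifting preserves
lengths and $\varpi$ is $1$-Lipschitz. Hence $(\widetilde\mu_t)$ is a geodesic
of boundedly supported measures, and
$\mathscr W_2(\widetilde\mu_0,\widetilde\mu_1)=\mathscr W_2(\mu_0,\mu_1)$.

For $t\in\{0,1\}$ let $f$ be the density of $\mu_t$. Since
$\varpi_\#\widetilde\mu_t=\mu_t$, the measure $\widetilde\mu_t$ has a density
$\tilde f$ with $\sum_g\tilde f\circ g=f\circ\varpi$. In particular
$\tilde f\le f\circ\varpi$, so
\[
\Ent_{\widetilde\mm}(\widetilde\mu_t)\le\int\log(f\circ\varpi)\,d\widetilde\mu_t
=\Ent_\mm(\mu_t),\qquad t=0,1 .
\]

Now let $0<t<1$. By Lemma~\ref{lem:cover}, $\widetilde\mu_t$ has finite
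entropy. Suppose that two geodesics in the support of $\Pi$ meet at time $t$.
By cyclical monotonicity they have the same length, and the path that follows
the first until time $t$ and the second afterwards is minimizing. Geodesics do
not branch, so the two coincide, and so do their chosen lifts. Therefore
$\varpi$ is injective on a set of full $\widetilde\mu_t$-measure. As $\varpi$
locally preserves the reference measure, this gives
$\Ent_\mm(\mu_t)=\Ent_{\widetilde\mm}(\widetilde\mu_t)$. Inequality
\eqref{eq:CD} for $(\mu_t)$ now follows from the same inequality for
$(\widetilde\mu_t)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS}
G.~Aishwarya, L.~Rotem, and Y.~Shenfeld, \emph{Sectional curvature and matrix
displacement convexity}, arXiv:2509.23399 (2025).

\bibitem{AKP}
S.~Alexander, V.~Kapovitch, and A.~Petrunin, \emph{Alexandrov Geometry:
Foundations}, Graduate Studies in Mathematics, vol.~236, American Mathematical
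Society, 2024.

\bibitem{AGMR}
L.~Ambrosio, N.~Gigli, A.~Mondino, and T.~Rajala, \emph{Riemannian Ricci
curvature lower bounds in metric measure spaces with $\sigma$-finite measure},
Trans. Amer. Math. Soc. \textbf{367} (2015), 4661--4701.

\bibitem{AGS}
L.~Ambrosio, N.~Gigli, and G.~Savar\'e, \emph{Metric measure spaces with
Riemannian Ricci curvature bounded from below}, Duke Math. J. \textbf{163}
(2014), 1405--1490.

\bibitem{Brown}
K.~S. Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra
\textbf{44} (1987), 45--75.

\bibitem{BGP}
Yu.~Burago, M.~Gromov, and G.~Perelman, \emph{A.~D. Alexandrov spaces with
curvature bounded below}, Russian Math. Surveys \textbf{47} (1992), no.~2,
1--58.

\bibitem{Dahl}
J.~Dahl, \emph{Alexandrov curvature of convex hypersurfaces in Hilbert space},
arXiv:0912.1825 (2009).

\bibitem{GMS}
N.~Gigli, A.~Mondino, and G.~Savar\'e, \emph{Convergence of pointed non-compact
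metric measure spaces and stability of Ricci curvature bounds and heat flows},
Proc. Lond. Math. Soc. \textbf{111} (2015), 1071--1129.

\bibitem{Houghton}
C.~H. Houghton, \emph{The first cohomology of a group with permutation module
coefficients}, Arch. Math. \textbf{31} (1978), 254--258.

\bibitem{JiangYao}
Y.~Jiang and X.~Yao, \emph{Fiber bundle theorems for collapsing Alexandrov
spaces}, arXiv:2612.03920 (2026).

\bibitem{Kapovitch}
V.~Kapovitch, \emph{Restrictions on collapsing with a lower sectional curvature
bound}, Math. Z. \textbf{249} (2005), 519--539.

\bibitem{KPT}
V.~Kapovitch, A.~Petrunin, and W.~Tuschmann, \emph{Nilpotency, almost
nonnegative curvature, and the gradient flow on Alexandrov spaces}, Ann. of
Math. \textbf{171} (2010), 343--373.

\bibitem{Lebedeva}
N.~Lebedeva, \emph{The boundary conjecture for Alexandrov spaces},
arXiv:2612.22842 (2026).

\bibitem{LV}
J.~Lott and C.~Villani, \emph{Ricci curvature for metric-measure spaces via
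optimal transport}, Ann. of Math. \textbf{169} (2009), 903--991.

\bibitem{MY}
A.~Mitsuishi and T.~Yamaguchi, \emph{Locally Lipschitz contractibility of
Alexandrov spaces and its applications}, arXiv:1303.0655 (2013).

\bibitem{PerMorse}
G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces},
St.~Petersburg Math. J. \textbf{5} (1994), 205--213.

\bibitem{PerCollapse}
G.~Perelman, \emph{Collapsing with no proper extremal subsets}, Comparison
Geometry, MSRI Publications, vol.~30, Cambridge University Press, 1997,
pp.~149--155.

\bibitem{PetPar}
A.~Petrunin, \emph{Parallel transportation for Alexandrov space with curvature
bounded below}, Geom. Funct. Anal. \textbf{8} (1998), 123--148.

\bibitem{PetSemi}
A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surveys in
Differential Geometry, vol.~XI, International Press, 2007, pp.~137--201.

\bibitem{PetLVS}
A.~Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math.
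\textbf{4} (2011), 53--64.

\bibitem{Plaut}
C.~Plaut, \emph{Metric spaces of curvature $\ge k$}, Handbook of Geometric
Topology, North-Holland, 2002, pp.~819--898.

\bibitem{Serres}
J.~Serres, \emph{Alexandrov spaces with non negative curvature and displacement
convexity of the entropy tensor}, arXiv:2606.25582 (2026).

\bibitem{Sturm}
K.-T. Sturm, \emph{On the geometry of metric measure spaces.~I}, Acta Math.
\textbf{196} (2006), 65--131.

\bibitem{Villani}
C.~Villani, \emph{Optimal Transport: Old and New}, Grundlehren der
mathematischen Wissenschaften, vol.~338, Springer, 2009.

\bibitem{XuYao}
S.~Xu and X.~Yao, \emph{Margulis lemma and Hurewicz fibration theorem on
Alexandrov spaces}, arXiv:1902.10973 (2019).

\bibitem{Yamaguchi}
T.~Yamaguchi, \emph{Collapsing and pinching under a lower curvature bound},
Ann. of Math. \textbf{133} (1991), 317--357.

\end{thebibliography}
\end{document}
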